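\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{corA}[thmA]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{Remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbf Z}
\newcommand{\Q}{\mathbf Q}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\A}{\mathbf A}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Zbar}{\overline{\Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\cS}{\mathcal S}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cP}{\mathcal P}
\newcommand{\cO}{\mathcal O}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fd}{\mathfrak d}
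\newcommand{\fC}{\mathfrak C}
\newcommand{\fX}{\mathfrak X}
\newcommand{\Nm}{\mathrm N}
\newcommand{\Lalg}{L^{\mathrm{alg}}}
\newcommand{\muloc}{\mu_p^{\mathrm{loc}}}
\newcommand{\vp}{\varphi}
\newcommand{\ot}{\otimes}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\ord}{ord}

\title[Anticyclotomic Hecke $L$-values at arbitrary primes]{On the valuation of anticyclotomic Hecke $L$-values for CM fields at arbitrary primes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11F67, 11R23, 11G15, 14K25}

\begin{document}
\begin{abstract}
We determine the $p$-adic valuation of the central $L$-values of a self-dual Hecke character of a CM field along the anticyclotomic $\Z_\ell$-extension attached to any prime of degree one. The prime $p\neq\ell$ is arbitrary; in particular it need not be ordinary. The result is uniform in $p$, and it follows that the primes dividing some non-zero $L$-value in the tower have density zero. The proof rests on a linear independence theorem for theta functions modulo $p$.
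\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
This article concerns the divisibility of central Hecke $L$-values of a CM field by a prime $p$, with no assumption on the decomposition of $p$ in that field. Let $K$ be a CM field, let $F$ be its maximal real subfield, of degree $d$ and discriminant $D_F$, and let $\epsilon$ be the quadratic character of $K/F$. Let $\chi$ be a Hecke character of $K$ which is \emph{self-dual}, that is, $\chi|_{\A_F^\times}=\epsilon|\cdot|_{\A_F}$. There are a CM type $\Sigma$ and $\kappa\in\Z_{\geq0}[\Sigma]$ such that $\chi_\sigma(z)=z^{1+\kappa_\sigma}\bar z^{-\kappa_\sigma}$ for $\sigma\in\Sigma$. The centre of the functional equation of $L(s,\chi)$ is $s=0$.

The torus $\C^\Sigma/\cO_K$ extends to an abelian scheme over the ring $\Zbar$ of algebraic integers. Choose $\Omega\in\C^\times$ so that $\Omega\bigwedge_\sigma dz_\sigma$ generates its invariant $d$-forms, and $\Omega_\sigma\in\C^\times$ so that $\Omega_\sigma dz_\sigma$ generates the integral $1$-forms on the line $\C\,dz_\sigma$. With the usual multi-index notation, the number
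\[\Lalg(\chi)=\frac{\kappa!\,\pi^\kappa\,L(0,\chi)}{\Omega\cdot\Omega_\Sigma^{2\kappa}}\]
is algebraic.

Fix a prime $\fl$ of $F$ above a rational prime $\ell$, and put $f=[F_\fl:\Q_\ell]$. Let $\Gamma\simeq\Z_\ell^f$ be the Galois group of the anticyclotomic $\Z_\ell^f$-extension of $K$ unramified outside $\fl$. Let $\fX$ be the group of finite order characters of $\Gamma$, and let $\fX^+$ be the set of $\nu\in\fX$ for which $\chi\nu$ has root number $+1$. For the other $\nu$ the central value is zero.

For each prime $p\neq\ell$ fix an isomorphism $\iota_p\colon\C\simeq\C_p$, and let $v_p$ be the resulting valuation of $\C$ with $v_p(p)=1$. Let $\fC^-$ be the product of the primes of $F$ which do not split in $K$ and at which $\chi$ ramifies. For non-split $v\nmid p$ we have the local invariant of Finis and Hsieh,
\[\mu_p(\chi_v)=\inf_{x\in K_v^\times}v_p(\chi_v(x)-1).\]
In Definition \ref{D:loc} we attach to the places above $p$ a further invariant $\muloc(\chi)$. It measures the norm of an explicit linear form on the sections of the theta bundle over the $p$-divisible group of a CM abelian variety. Put
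\[\mu_p(\chi)=\muloc(\chi)+\sum_{v\mid\fC^-,\ v\nmid p\fl}\mu_p(\chi_v),\qquad n_p=\ord_\ell\bigl(p^{2(\ell-1)}-1\bigr).\]

\begin{thmA}\label{T:A}
Suppose that $F_\fl=\Q_\ell$. There is a constant $c$, independent of $p$, with the following property. For every prime $p\neq\ell$ and every $\nu\in\fX^+$ of order $\ell^n$ with $n\geq 2n_p+c$,
\[v_p\bigl(\Lalg(\chi\nu)\bigr)=\mu_p(\chi).\]
If $p$ is odd and prime to the conductor of $\chi$, and either $\kappa=0$ or $p\nmid\kappa!D_F$, then $\muloc(\chi)=0$.
\end{thmA}

The prime $\fl$ may be split, inert or ramified in $K$. The prime $p$ may be $2$, ramify in $K$ or divide the conductor, and the reduction of $\C^\Sigma/\cO_K$ at $p$ may have any Newton polygon. The term $\muloc(\chi)$ cannot be omitted in general, even when $\chi$ and $K$ are unramified at $p$ (Remark \ref{R:example}). The uniformity in $p$ has the following consequence, which is an analogue of Horie's theorem \cite{Hor} on class numbers in $\Z_\ell$-extensions of $\Q$.

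\begin{corA}\label{C:B}
Suppose that $F_\fl=\Q_\ell$. For $p$ in a set of primes of density one, every non-zero $\Lalg(\chi\nu)$ with $\nu\in\fX$ is a unit at all places above $p$.
\end{corA}

Both statements are deduced from a result valid for primes $\fl$ of any degree.

\begin{thmA}\label{T:C}
There is an integer $c\geq0$ such that the following holds for every prime $p\neq\ell$ and every $\nu\in\fX^+$ of order $\ell^n$ with $n>2c+1$. We have $v_p(\Lalg(\chi\nu))\geq\mu_p(\chi)$, and there is $\nu'\in\fX$ of order dividing $\ell^{\lceil n/2\rceil+c}$ with
\[v_p\bigl(\Lalg(\chi\nu\nu')\bigr)=\mu_p(\chi).\]
\end{thmA}

When $\Sigma$ is $p$-ordinary and $p\nmid 2D_F$, Hsieh \cite{Hs14}, building on Hida \cite{Hi10}, showed that $\sum_{v\mid\fC^-}\mu_p(\chi_v)$ is the $\mu$-invariant of the anticyclotomic Katz $p$-adic $L$-function of a self-dual $\chi$ of root number $+1$. That measure is not available at a non-ordinary prime. Theorem \ref{T:A} is a form of Hsieh's formula which makes sense, and holds, at every $p$.

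The case $\ell\neq p$ was studied for ordinary $p$ in \cite{Hi04} and \cite{Hs12}, through CM points on Hilbert modular varieties. A gap was later found in the density theorem used there, and its repair gives infinitely many twists rather than almost all; see the introduction of \cite{BHTY}. For general CM fields, the strongest result we know of is due to Burungale, He, Tian and Ye \cite{BHTY}. Using Ratner's theorem, they determine the valuation for all but finitely many $\nu\in\fX^+$ when $F_\fl=\Q_\ell$, $\Sigma$ is $p$-ordinary, $p\nmid 6D_F$, and $\fl$ is split or prime to the conductor. Non-ordinary $p$ had been treated for imaginary quadratic fields: by Finis \cite{Fin} for split $\ell$, and by Burungale, He, Kobayashi and Ota \cite{BHKO} for inert $\ell$ and $\kappa=0$. All these results concern one $p$ at a time. Corollary \ref{C:B} requires both uniformity and the non-ordinary primes, which have positive density. For $\fl$ ramified in $K$, even the non-vanishing of the complex $L$-values implied by Theorem \ref{T:A} is not covered by \cite{BHTY}.

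We do not treat $\ell=p$ or characters that are not self-dual, and for $f>1$ we do not prove equality for almost all $\nu$. At the finitely many primes excluded by the last sentence of Theorem \ref{T:A}, the invariant $\muloc(\chi)$ is given by a finite computation but not by a closed formula.

Our starting point is that of Finis. The central value is the square of a period of a theta function on $\mathrm U(1)$ (\cite{RZ}, \cite{Yang}), and theta functions on a CM abelian variety $A$ have an integral structure at every prime. His proof uses elliptic units, and it had not been extended to CM fields (cf.\ \cite[\S1.1]{BHTY}). We add three ingredients.

First, the integral structure is compared with the N\'eron period by Moret-Bailly's key formula \cite{MB}. The weight and the ramification at $p$ are absorbed into one linear form on a finite subscheme of $A$.

Second, at $\fl$ we use translates of a fixed vector by large elements of the Heisenberg group. They are eigenvectors for a small open subgroup of $\mathrm U(1)$, however $\fl$ decomposes in $K$; compare the minimal vectors of \cite{HNS}. Averaging over nearby characters, as in Sinnott's proof of Washington's theorem \cite{Sin}, then leaves a sum with a bounded number of terms.

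Third, we prove that these terms are linearly independent modulo $p$ (Theorem \ref{T:indep}). This takes the place of Hida's linear independence of modular forms. We expand a determinant of theta functions and separate its terms by the action of a Galois group of an isogeny. The argument does not see the reduction type of $A$. It also works in characteristic zero, and spreading it out gives the uniformity in $p$.

After fixing notation in \S\ref{S:notation}, we recall the period formula and compute the local integrals in \S\ref{S:period}. The integral structure and the invariant $\muloc(\chi)$ are the subject of \S\ref{S:theta}. The independence theorem is proved in \S\ref{S:indep}, and the main results in \S\ref{S:proof}.

\section{Notation and definitions}\label{S:notation}
\subsection{}
We write $x\mapsto\bar x$ for the conjugation of $K$ and $\Nm x=x\bar x$. Let $\fd$ be the different of $F$ and $D_K$ the discriminant of $K$. For a place $v$ of $F$ put $K_v=K\ot_FF_v$. If $v$ is finite, $\cO_v$ is the ring of integers of $F_v$, $q_v$ is the order of its residue field, and $e_v\in\{1,2\}$ is the ramification index of $v$ in $K$. Let $\psi$ be the character of $\A_F/F$ with $\psi_\infty(u)=e^{2\pi i\Tr u}$. We use Lebesgue measure on $\R$ and give $\cO_v$ volume one. For Schwartz functions $\vp,\vp'\in\cS(F_v)$ we have the \emph{bilinear} form $(\vp,\vp')=\int\vp\vp'\,du$. For finite $v$, let $\vp_v^0$ be the characteristic function of $\cO_v$.

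\subsection{}
Let $T$ be the torus of elements of norm one in $K$, and put $T_v=T(F_v)$. The maximal compact subgroup $U_v$ of $T_v$ is given volume one at every place. Let $U^\fl$ be the product of the $U_v$ over the finite $v\neq\fl$, and put
\[\cG=T(F)\backslash T(\A_{F,f})/U^\fl .\]
This group is compact, and $U_\fl\to\cG$ has finite kernel and open image. The torsion subgroup $\Delta$ of $\cG$ is finite, and the map $x\mapsto x/\bar x$ identifies $\Gamma$ with $\cG/\Delta$. We view $\nu\in\fX$ as a character of $T(\A_F)$; the corresponding Hecke character is $x\mapsto\nu(x/\bar x)$.

\subsection{}
Given $p\neq\ell$, let $R\subset\C$ be the valuation ring of $v_p$ and $\kk=\overline{\mathbf F}_p$ its residue field. A \emph{unit} is an element of $R^\times$, unless we say otherwise. For finite $v\nmid p$, the values of $\chi_v$ and the powers of $q_v^{1/2}$ are units. The lattice $\cS(F_v,R)$ of $R$-valued Schwartz functions is therefore stable under the Fourier transform. An element of it is \emph{primitive} if its reduction is non-zero. The auxiliary choices made below may depend on $p$, but they will be the same for all but finitely many $p$. We assume that $\fX^+$ is non-empty.

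\section{Theta periods}\label{S:period}
\subsection{The Weil representation}\label{SS:Weil}
Let $\tau\in K$ with $\bar\tau=-\tau$ and $y_\sigma:=\mathrm{Im}\,\sigma(\tau)>0$ for $\sigma\in\Sigma$. Put
\[\delta=(2\tau)^{-1},\qquad\pair{x}{x'}=\delta(x\bar x'-\bar xx'),\qquad\Lambda=\cO_F\tau\oplus\fd^{-1}.\]
The lattice $\Lambda$ is self-dual for $\Tr_{F/\Q}\pair{\,}{\,}$. For $x=a\tau+b\in K_v$ define an operator on $\cS(F_v)$ by $\rho(x)\vp(u)=\psi(bu+ab/2)\vp(u+a)$. Then
\begin{equation}\label{E:Heis}
\rho(x)\rho(x')=\psi\bigl(\pair{x}{x'}/2\bigr)\rho(x+x'),\qquad(\rho(x)\vp,\vp')=(\vp,\rho(\bar x)\vp').
\end{equation}
Every $t\neq1$ in $T_v$ is uniquely of the form $\xi/\bar\xi$ with $\xi=u+\delta/2$ and $u\in F_v$. Put $\chi^*=\chi|\cdot|_{\A_K}^{-1/2}$. The Weil representation of $T_v$ attached to $\chi$ is given by
\begin{equation}\label{E:Weil}
\omega_\chi(t)=\gamma_v^{-1}\chi_v^*(\xi)^{-1}|\xi/\delta|_{K_v}^{1/2}\int_{K_v}\psi(u\Nm x)\rho(x)\,dx,
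\end{equation}
where $\gamma_v$ is the Weil index of $\psi\circ\Nm$ and $dx$ is self-dual for $\psi(\pair{\,}{\,})$. We use the following known facts (see \cite{MS}, \cite[\S\S6, 8]{HKS} and \cite{Yang}).
\begin{itemize}
\item[(W1)] $\omega_\chi$ is a smooth unitary representation, and $\omega_\chi(t)\rho(x)=\rho(tx)\omega_\chi(t)$. The linear form $\Theta(\vp)=\sum_{u\in F}\vp(u)$ on $\cS(\A_F)$ is invariant under $\rho(K)$ and $\omega_\chi(T(F))$.
\item[(W2)] (Epsilon dichotomy.) At a non-split place $v$, the space of $T_v$-invariants has dimension one for exactly one of the two classes of $\tau$ modulo $\Nm K_v^\times$, and is zero for the other. These local classes come from a global $\tau$ if and only if $\chi$ has root number $+1$.
\end{itemize}
By \eqref{E:Weil} we have $\omega_{\chi\nu}=\nu^{-1}\omega_\chi$, the operators $\omega_\chi(t)$ are symmetric for $(\,,\,)$, and they preserve $\cS(F_v,R)$ for finite $v\nmid p$.

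Identify $K\ot\R$ with $\C^\Sigma$. For $z\in\C^\Sigma$ put
\[g_z(u)=\exp\Tr\Bigl(\frac{\pi z^2}{2y}+\pi i\tau u^2+2\pi iuz\Bigr),\qquad\vp_\infty=\partial_z^\kappa g_z\big|_{z=0}\in\cS(F\ot\R).\]
Then $g_z=e^{\pi\Tr(|z|^2/2y)}\rho(z)g_0$. At a real place, a Gaussian integral shows that the operator \eqref{E:Weil} multiplies $g_0$ by $\chi_\sigma^*(\xi)^{-1}\xi/|\xi|=t^{-\kappa_\sigma}$. Hence $\omega_\chi(t)g_z=t^{-\kappa}g_{tz}$, and $\vp_\infty$ is invariant under $T(F\ot\R)$. In particular $y_\sigma>0$ is the condition that (W2) imposes at $\sigma$. Put $Y=\prod_\sigma2y_\sigma$. From $(g_z,g_{z'})=Y^{-1/2}e^{-\pi\Tr(zz'/y)}$ we get
\begin{equation}\label{E:arch}
(\vp_\infty,\vp_\infty)=Y^{-1/2}\,\kappa!\,(-\pi/y)^\kappa .
\end{equation}

We take for $\tau$ the element given by (W2) for $\chi\nu$, for some $\nu\in\fX^+$. It then serves for every $\nu\in\fX^+$. Indeed $\nu$ is trivial on $T_v$ for non-split $v\neq\fl$, and the class at $\fl$ is determined by the others through the product formula. We may still multiply $\tau$ by an element of $\Nm K^\times$.

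\subsection{The period formula}
For finite $v$ and $\vp\in\cS(F_v)$ put
\[J_v(\chi,\vp)=\frac{m_v}{L(0,\chi_v)}\int_{T_v}(\omega_\chi(t)\vp,\vp)\,dt,\qquad m_v=\frac{L(1,\epsilon_v)}{e_v}.\]
The standard unramified computation reads as follows.
\begin{itemize}
\item[(W3)] If $v\nmid2$, $\chi_v$ is unramified and $\Lambda_v$ is stable under $\cO_K$, then $\vp^0_v$ is fixed by $U_v$ and $J_v(\chi,\vp_v^0)=1$.
\end{itemize}
Suppose that $p$ is odd and prime to the conductor of $\chi$. Then $K/F$ is unramified above $p$. By (W2), (W3) and weak approximation, we can and do choose $\tau$ so that
\begin{equation}\label{E:good}
\Lambda\ot\Z_p=\fd^{-1}\cO_K\ot\Z_p .
\end{equation}

For $\vp=\vp_\infty\ot\bigotimes_v\vp_v$ put $\cP_\chi(\vp)=\int_{T(F)\backslash T(\A_F)}\Theta(\omega_\chi(t)\vp)\,dt$. The Rallis inner product formula for $\mathrm U(1)\times\mathrm U(1)$ \cite[\S2]{Yang} takes the form
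\begin{equation}\label{E:Rallis}
\cP_\chi(\vp)^2=\frac{|D_K|^{1/2}}{(2\pi)^d|D_F|}\cdot L(0,\chi)\cdot(\vp_\infty,\vp_\infty)\prod_{v<\infty}J_v(\chi,\vp_v).
\end{equation}
Let us explain the normalization. The formula is usually stated for $\cP_\chi(\vp)\overline{\cP_\chi(\vp')}$. As $\omega_\chi(t)$ is unitary and symmetric, $\overline{\cP_\chi(\vp')}=\cP_\chi(\overline{\vp'})$, and we take $\vp'=\bar\vp$. The global constant is $\mathrm{vol}(T(F)\backslash T(\A_F))/2L(1,\epsilon)$. The volume equals $2L(1,\epsilon)|D_K/D_F|^{1/2}(2\pi)^{-d}\prod_ve_v^{-1}$, since $T$ has Tamagawa number $2$. A further $|D_F|^{-1/2}$ comes from the Tamagawa measure of $\A_F$.

\subsection{Local integrals at non-split places}
\begin{lm}\label{L:nonsplit}
Let $v\nmid p$ be finite and non-split, and let $\vp_v\in\cS(F_v,R)$ be primitive and fixed by $\omega_\chi(T_v)$. Then $v_p((\vp_v,\vp_v))=-v_p(m_v)-\mu_p(\chi_v)$. Consequently $v_p(J_v(\chi,\vp_v))$ is $-\mu_p(\chi_v)$ if $\chi_v$ is ramified, and $0$ otherwise.
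\end{lm}
\begin{proof}
The projector $\Pi=\int_{T_v}\omega_\chi(t)dt$ is symmetric of rank one, so
\begin{equation}\label{E:proj}
(\Pi\vp,\vp')=(\vp,\vp_v)(\vp',\vp_v)/(\vp_v,\vp_v).
\end{equation}
The map sending $\vp\ot\vp'$ to $\Phi(x)=(\rho(x)\vp,\vp')$ is a partial Fourier transform, and it identifies $\cS(F_v,R)^{\ot2}$ with $\cS(K_v,R)$. So \eqref{E:proj} is a linear form in $\Phi$, whose least valuation on $\cS(K_v,R)$ is $-v_p((\vp_v,\vp_v))$. It is given by integration against a Schwartz function, so this least valuation is attained at some $\Phi$ supported in $K_v^\times$.

In the coordinate $u$ of \eqref{E:Weil}, the Haar measure of $T_v$ is a unit times $m_v|\xi|_{K_v}^{-1}du$. Indeed, if $\cO_{K_v}=\cO_v[\theta]$, then $\int_{F_v}|u+\theta|_{K_v}^{-1}du$ is $1+q_v^{-1}$ for $v$ inert and $2$ for $v$ ramified. Hence, for $\Phi$ supported in $K_v^\times$, our linear form is a unit times
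\[m_v\int_{K_v}\Phi(x)A(\Nm x)\,dx,\qquad A(\beta)=\int_{F_v}G(u)\psi(\beta u)\,du,\quad G(u)=\chi_v(u+\delta/2)^{-1}.\]
The integral $A(\beta)$, taken over a large ball, is the partial Gauss sum of \cite{Hs14}. Let $\beta_0\in F_v^\times$ be a non-norm. Replacing $\tau$ by $\tau/\beta_0$ replaces $A(\beta)$ by a non-zero multiple of $A(\beta_0\beta)$, and it replaces $\Pi$ by $0$, by (W2). So $A$ vanishes on non-norms (cf.\ \cite[Lemma 6.1]{Hs14}). It remains to show that the $A(\beta)$ with $\beta\neq0$ generate the same ideal of $R$ as the $\chi_v(x)-1$.

One inclusion follows from $A(\beta)=\int(G(u)-1)\psi(\beta u)du$. Conversely, by Fourier inversion each difference $G(u)-G(u')$ is an $R$-linear combination of the $A(\beta)$ with $\beta\neq0$. So $G$ is constant modulo the ideal they generate. For large $u$ we have $G(u)=\chi_v(u)^{-1}$. Thus $\chi_v\equiv1$ on $F_v^\times$ and $G\equiv1$. Since $F_v^\times$ and $F_v+\delta/2$ generate $K_v^\times$, we get $\chi_v\equiv1$.

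For the last assertion, note that $L(0,\chi_v)=1$ if $\chi_v$ is ramified, and $v_p(L(0,\chi_v))=-\mu_p(\chi_v)$ if it is not.
\end{proof}

\subsection{Local integrals at split places}\label{SS:split}
Let $v=w\bar w$ be finite and split. Let $\vp\mapsto\vp^\flat$ be the passage to the Schr\"odinger model for the decomposition $K_v=K_w\oplus K_{\bar w}$. It is a composite of Fourier transforms, dilations and multiplications by functions $\psi(au^2)$, so it preserves $\cS(F_v,R)$ if $v\nmid p$. For a suitable identification $T_v=F_v^\times$ we have
\[(\omega_\chi(t)\vp)^\flat(u)=\chi_w(t)\vp^\flat(tu),\qquad(\vp,\vp')=c_v\int\vp^\flat(u)\,\widehat{\vp'^\flat}(b_vu)\,du,\]
with constants $b_v\in F_v^\times$ and $c_v\in\C^\times$. The second identity holds because \eqref{E:Heis} determines the form up to a scalar, and conjugation exchanges $K_w$ and $K_{\bar w}$. If $v\nmid p$, both forms are $R$-valued with non-zero reduction, so $c_v$ is a unit. Tate's local functional equation gives
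\begin{equation}\label{E:split}
J_v(\chi,\vp)=c_v'\,\zeta(\vp)^2,\qquad\zeta(\vp)=L(0,\chi_w)^{-1}\int_{F_v^\times}\vp^\flat(u)\chi_w(u)\,d^\times u,
\end{equation}
where $\cO_v^\times$ has volume one, and $c_v'$ is $c_v\chi_w(b_v)\varepsilon(0,\chi_w,\psi)$ times a power of $q_v^{1/2}$. Thus $c'_v$ is a unit if $v\nmid p$. For any $v$, an unramified twist of finite order multiplies $c'_v$ by a root of unity.

\subsection{Choice of the local vectors}\label{SS:vectors}
For each finite $v\neq\fl$ we choose a $\Qbar$-valued vector $\vp_v$ fixed by $U_v$. Where (W3) applies, $\vp_v=\vp_v^0$. At the other non-split places, $\vp_v$ spans the invariants and is primitive if $v\nmid p$. At the other split places, $\vp_v^\flat$ is the characteristic function of $\cO_v$ if $\chi_w$ is unramified, and $\chi_w^{-1}$ times that of $\cO_v^\times$ if not; so $\zeta(\vp_v)=1$. By Lemma \ref{L:nonsplit} and \eqref{E:split}, for every $\nu\in\fX$,
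\begin{equation}\label{E:away}
\sum_{v\neq\fl}v_p\bigl(J_v(\chi\nu,\vp_v)\bigr)=\sum_{v\mid p}v_p\bigl(J_v(\chi,\vp_v)\bigr)-\sum_{v\mid\fC^-,\ v\nmid p\fl}\mu_p(\chi_v).
\end{equation}

At $\fl$ the vector will vary. Fix an open pro-$\ell$ subgroup $V$ of $U_\fl$ on which the logarithm is injective and such that $\omega_\chi(V)$ fixes $\vp_\fl^0$. It embeds in $\Gamma$ as an open subgroup.

\begin{lm}\label{L:l}
If $\nu\in\fX^+$ has order larger than a bound independent of $p$, then
\[\min_{\vp\in\cS(F_\fl,R)}v_p\bigl(J_\fl(\chi\nu,\vp)\bigr)=-2v_p([U_\fl:V]).\]
\end{lm}
\begin{proof}
For $\nu$ of large order, $(\chi\nu)_\fl$ is non-trivial on a pro-$\ell$ group of local units. So its $L$-factor is $1$, and it is non-trivial modulo $p$.

If $\fl$ is non-split, \eqref{E:proj} and Lemma \ref{L:nonsplit} for $\chi\nu$ show that the minimum is $2v_p(m_\fl)$. Up to powers of $\ell$, both $m_\fl^{-1}$ and $[U_\fl:V]$ equal $q_\fl+1$ in the inert case and $2$ in the ramified case.

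If $\fl$ is split, $\zeta(\vp)$ is a finite $R$-linear combination of volumes of open pro-$\ell$ subgroups of $\cO_\fl^\times$, and the volume of a small such subgroup is one of its values. So the minimum is $-2v_p(q_\fl-1)$ by \eqref{E:split}, and $[U_\fl:V]$ is $q_\fl-1$ times a power of $\ell$.
\end{proof}

\section{Theta functions with complex multiplication}\label{S:theta}
\subsection{Integral structure}
For $\vp\in\cS(\A_{F,f})$ put $\vartheta_\vp(z)=\Theta(g_z\ot\vp)$, a holomorphic function on $\C^\Sigma$. Let $\vartheta^0$ correspond to $\vp^0=\bigotimes_v\vp^0_v$. Its factor of automorphy for $\Lambda$ is in Appell--Humbert normal form, with Hermitian form $\Tr(z\bar z'/y)$. It defines a symmetric line bundle $\cL$ of degree one on $A=\C^\Sigma/\Lambda$, rigidified at the origin. For $N\geq1$, let $\cL_N$ be its pull-back to $A_N=\C^\Sigma/N\Lambda$. An order of $K$ acts on these varieties, and all these objects extend uniquely over $\Zbar$.

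The sections of $\cL_N$ over $\C$ are the $\vartheta_\vp$ with $\vp$ of \emph{level} $N$, that is, supported on $N^{-1}\widehat\cO_F$ and periodic modulo $N\widehat\cO_F$. For $x\in\A_{K,f}$, let $[x]\in K/N\Lambda\subset A_N$ be the torsion point defined by $-x$. Since $\Theta$ is invariant under $\rho(K)$, the operator $\rho(x)$ acts on theta functions as a translation by $[x]$ followed by multiplication by a nowhere vanishing function. For $x\in N^{-1}\widehat\Lambda$ it is an element of finite order of the theta group of $\cL_N$ \cite[\S23]{Mum}. Being of finite order, it is defined over $\Zbar$. So the $\rho(x)$ act also on the sections over $R$ and over $\kk$, after raising the level.

Let $\Omega_A\bigwedge dz_\sigma$ generate the invariant $d$-forms of $A$ over $\Zbar$, and choose $\Omega_\vartheta$ with
\begin{equation}\label{E:Omega}
\Omega_\vartheta^2=(2\pi)^{-d}|D_F|^{-1/2}\Omega_A .
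\end{equation}
For a Schwartz function $\vp$ on the finite adeles $\A_{F,f}^p$ away from $p$, put $s_\vp=\Omega_\vartheta^{-1}\vartheta_{\vp_p^0\ot\vp}$.

\begin{lm}\label{L:integral}
The section $\Omega_\vartheta^{-1}\vartheta^0$ generates $H^0(A_{/\Zbar},\cL)$. If $p\nmid N$, then $\vp\mapsto s_\vp$ is an isomorphism from the $R$-valued functions of level $N$ onto $H^0(A_{N/R},\cL_N)$.
\end{lm}
\begin{proof}
Let $s$ generate $H^0(A_{/\Zbar},\cL)$ and put $\alpha=\Omega_A\bigwedge dz_\sigma$. Let $\|s\|^2$ be the mean of $|s(z)|^2e^{-\pi\Tr(|z|^2/y)}$ over $A(\C)$, and let $\|\alpha\|^2=|\int_{A(\C)}\alpha\wedge\bar\alpha|$. Moret-Bailly's key formula \cite{MB} trivializes $H^0(A,\cL)^{\ot8}\ot H^0(A,\Omega^d)^{\ot4}$ over $\Zbar$ and computes the norm of the trivialization. It says that $(2\pi)^{-d}\|s\|^2\|\alpha\|$ is the absolute value of an algebraic unit, and so is itself an algebraic unit. Now
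\[\|\vartheta^0\|^2=|D_F|^{-1/2}Y^{-1/2},\qquad\|\alpha\|=|\Omega_A|\,Y^{1/2}.\]
Writing $\vartheta^0=as$, we find that $|a|/|\Omega_\vartheta|\in\Zbar^\times$. The map $z\mapsto\bar z$ preserves $\Lambda$, and $\overline{\vartheta^0(\bar z)}=\vartheta^0(z)$. So $(A,\cL)$ is isomorphic to its complex conjugate, and $\bar a/a$ and $\overline\Omega_A/\Omega_A$ lie in $\Zbar^\times$. Hence $a/\Omega_\vartheta\in\Zbar^\times$.

Let $x$ run over representatives of $N^{-1}\widehat\Lambda/\widehat\Lambda$ with zero component at $p$. The $N^{2d}$ translates $\rho(x)\vp^0$ form a basis of the $R$-valued functions of level $N$. The corresponding sections are integral. Their reductions are non-zero eigenvectors of $\Lambda/N\Lambda$ with distinct characters, so they form a basis of $H^0(A_{N/\kk},\cL_N)$.
\end{proof}

\subsection{The local invariant at $p$}\label{SS:loc}
Write the vector $\vp_p=\bigotimes_{v\mid p}\vp_v$ of \S\ref{SS:vectors} as a finite sum
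\[\vp_p=\sum_ic_i\,\rho(x_i)\vp_p^0,\qquad c_i\neq0,\]
with $x_i\in K\ot\Q_p$ distinct modulo $\Lambda\ot\Z_p$. Let $Z\subset A_{/R}$ be the schematic closure of the union of the infinitesimal neighbourhoods of order $\sum_\sigma\kappa_\sigma$ of the points $[x_i]$. It is finite and flat over $R$, and its special fibre lies in $A_{/\kk}[p^\infty]$. Put $D_\sigma=\Omega_\sigma^{-1}\partial/\partial z_\sigma$. The expression
\[\lambda(s)=\sum_ic_i\,\bigl(D^\kappa\rho(x_i)s\bigr)(0)\]
depends only on the jets of $s$ at the points $[x_i]$. So it defines a non-zero linear form $\lambda\colon H^0(Z,\cL)\to\C$. Let $v_p(\lambda)$ be the least valuation of its values on this free $R$-module of finite rank.

If $p\nmid N$, the isogeny $A_N\to A$ is \'etale and is an isomorphism on $p$-divisible groups. We use it to view $Z$ as a subscheme of $A_N$, with $\cL_N|_Z=\cL|_Z$. For every $\vp\in\cS(\A^p_{F,f})$ we then have
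\begin{equation}\label{E:lambda}
\Theta(\vp_\infty\ot\vp_p\ot\vp)=\Omega_\vartheta\,\Omega_\Sigma^\kappa\cdot\lambda(s_\vp|_Z).
\end{equation}

\begin{defn}\label{D:loc}
Put $C_\tau=y^\kappa\cdot(\Omega_A/\Omega)\cdot(Y|D_F/D_K|)^{1/2}$, and define
\[\muloc(\chi)=2v_p(\lambda)+v_p(C_\tau)-\sum_{v\mid p}v_p\bigl(J_v(\chi,\vp_v)\bigr).\]
\end{defn}

When $\fX^+$ is infinite, the proof of Theorem \ref{T:C} shows that this number does not depend on the auxiliary choices.

\begin{prop}\label{P:loc}
Suppose that $p$ is odd and prime to the conductor of $\chi$. If $\kappa=0$, then $\muloc(\chi)=0$. If $p\nmid D_F$, then $0\leq\muloc(\chi)\leq2v_p(\kappa!)$.
\end{prop}
\begin{proof}
By \eqref{E:good} and (W3), we have $\vp_p=\vp_p^0$ and $J_v(\chi,\vp_v)=1$ for $v\mid p$. Up to units, $Y$ equals $|D_F|^{-1}$, $D_K$ equals $D_F^2$, and $\Omega_A/\Omega$ equals $|D_F|$. If $p\nmid D_F$, each $y_\sigma$ is a unit. So in both cases $C_\tau$ is a unit and $\muloc(\chi)=2v_p(\lambda)$. If $\kappa=0$, then $\lambda$ is the rigidification of $\cL$, and $v_p(\lambda)=0$.

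Suppose that $p\nmid D_F$. Then $p\nmid D_K$, and the $D_\sigma$ form a basis of the Lie algebra of $A_{/R}$. Let $X=(X_\sigma)$ be formal coordinates at the origin dual to this basis. Choose an even generator of $\cL$ over $R[[X]]$ with value $1$ at the origin, and let $E(z)$ be its expansion as a theta function. We claim that all derivatives $D^\beta E(0)$ lie in $R$. (For related integrality results at ordinary primes see \cite{BK}.)

By the theorem of the cube,
\[\frac{E(z+z'+z'')E(z)E(z')E(z'')}{E(z+z')E(z+z'')E(z'+z'')}\]
is a unit on the formal completion of $A^3_{/R}$. Differentiating its logarithm in $z'$ and $z''$ at $0$ gives
\[D_\sigma D_{\sigma'}\log E-c_{\sigma\sigma'}\in R[[X]],\qquad c_{\sigma\sigma'}=(D_\sigma D_{\sigma'}\log E)(0).\]
Put $B(z,z')=E(z+z')/E(z)E(z')$, and let $\alpha\in\cO_K$ be such that $\alpha$ and $\bar\alpha$ preserve $\Lambda$. Then $B(\alpha z,z')$ and $B(z,\bar\alpha z')$ are formal generators of the same rigidified line bundle on $A^2_{/R}$, so their ratio is a unit. Hence $(\sigma(\alpha)-\sigma'(\bar\alpha))c_{\sigma\sigma'}\in R$. Since $\sigma\neq\bar\sigma'$ and $p\nmid D_K$, the first factor is a unit for some such $\alpha$. So $c_{\sigma\sigma'}\in R$. The first derivatives of $\log E$ vanish at $0$ because $E$ is even. All derivatives of $\log E$ at $0$ are therefore integral, which proves the claim.

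It follows that $\lambda(Eh)=D^\kappa(Eh)(0)\in R$ for all $h\in R[[X]]$. On the other hand $\lambda(EX^\kappa)=\kappa!$.
\end{proof}

\begin{Remark}\label{R:example}
Let $K$ be imaginary quadratic, let $p$ be odd, inert and prime to the conductor, and let $\kappa=p$. The Hasse invariant of $A$ vanishes modulo $p$, so $D^p$ kills $R[[X]]/p$. Also $D^pE(0)=0$ since $E$ is even. By the Leibniz rule $v_p(\lambda)\geq1$. Thus $\muloc(\chi)=2$.
\end{Remark}

\section{Linear independence of theta functions modulo $p$}\label{S:indep}
\subsection{}
In this section $N$ and $N'$ are prime to $p$. Unless we say otherwise, all varieties are over $\kk$, and $Z$ is a non-empty finite closed subscheme of $A[p^\infty]$, viewed in every $A_N$.

We use two standard facts about an abelian variety $B\neq0$ with $K\subset\End(B)\ot\Q$. The rational Tate module $V_\ell B$ is free over $K\ot\Q_\ell$. If $\dim B=d$, then $K$ is its own commutant in $\End(B)\ot\Q$. By the first fact, $A$ has no proper non-zero abelian subvariety stable under an order of $K$. In particular the points $[Q]$ with $Q\in K_\fl$ are Zariski dense in $A$, and likewise at every level.

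\begin{lm}\label{L:one}
Let $s$ be a non-zero section of $\cL_N$. Then the restrictions $(\rho(Q)s)|_Z$ with $Q\in K_\fl$ span $H^0(Z,\cL)$.
\end{lm}
\begin{proof}
Let $\phi$ be a linear form on $H^0(Z,\cL)$ killing these restrictions. Choose a power $q$ of $p$ with $Z\subset A[q]$. Let $\cH$ be the part of the theta group scheme of $\cL_{N'q}$ lying over $A_{N'q}[q^2]$. It does not depend on $N'$. It acts on the sections of all the $\cL_{N'q}$, and it commutes with $\rho(x)$ for $x\in\A^p_{K,f}$, because the commutator is killed by two coprime integers.

As a scheme, $\cH$ is the $\mathbf G_m$-torsor attached to $\cL_{N'q}$ over $A_{N'q}[q^2]$. So the restriction of a section $s'$ to $A_{N'q}[q^2]$ is the same datum as the function $h\mapsto(hs')(0)$ on $\cH$. The map $A_{N'q}[q^2]\to A_{N'}[q]$ is faithfully flat, so pull-back of sections along it is injective. Therefore $\phi$ is induced by a linear form on the coordinate ring of $\cH$. This linear form acts on sections as an operator $\Xi$ which commutes with $\rho(\A^p_{K,f})$, and
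\[\phi(s'|_Z)=(\Xi s')(0)\qquad\text{for all }N'\text{ and all }s'\in H^0(A_{N'},\cL_{N'}).\]

By assumption $(\rho(Q)\Xi s)(0)=0$ for all $Q\in K_\fl$. So $\Xi s$ vanishes at all the points $[Q]$, and $\Xi s=0$. Hence $\phi$ kills $(\rho(x)s)|_Z$ for every $x\in\A_{K,f}^p$. The space $\cS(\A^p_{F,f},\kk)$ is irreducible under these operators, so by Lemma \ref{L:integral}, $\phi$ kills the restriction of every section of every $\cL_{N'}$. Finally $(A_{N'},\cL_{N'})\simeq(A,\cL^{N'^2})$. Since $\cL^3$ is very ample and $\cL^j$ is globally generated for $j\geq2$, this bundle restricts onto every subscheme of length at most $N'^2/3$. So $\phi=0$.
\end{proof}

\subsection{}
The next theorem is the heart of the proof.

\begin{thm}\label{T:indep}
Let $\eta_1,\dots,\eta_m\in T_\fl$ be distinct modulo $T(F)$, and let $s_1,\dots,s_m$ be non-zero sections of $\cL_N$.
\begin{itemize}
\item[(i)] There is a lattice $M\subset K_\fl$ such that, for every $P_0\in K_\fl$, the vectors
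\[\mathbf s(P)=\bigl((\rho(\eta_iP)s_i)|_Z\bigr)_{1\leq i\leq m},\qquad P\in P_0+M,\]
span $H^0(Z,\cL)^m$.
\item[(ii)] Suppose that the $s_i$ are given over $\Qbar$, and that $Z$ is the infinitesimal neighbourhood of the origin of a fixed order. Then one lattice $M$ has this property for the reductions of the $s_i$ at all places above all but finitely many primes $p$.
\end{itemize}
\end{thm}
\begin{proof}
\emph{Step 1: an abelian subvariety.} For $P\in K_\fl$ put $b(P)=([\eta_iP])_i$. Let $B_N\subset A_N^m$ be the Zariski closure of the divisible group $b(K_\fl)$. It is an abelian subvariety, stable under an order of $K$, and it projects onto each factor. The space $W=V_\ell B_N\subset(K\ot\Q_\ell)^m$ does not depend on $N$. Define $\Q_\ell$-linear maps $h_i\colon K_\fl\to\mathrm{Hom}_{\Q_\ell}(W,\Q_\ell)$ by
\[h_i(Q)(\gamma)=\Tr_{F_\fl/\Q_\ell}\pair{\gamma_{i,\fl}}{\eta_iQ}\qquad(\gamma=(\gamma_i)_i\in W).\]

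We claim that the $h_i$ are distinct. If $h_i=h_j$, then $\gamma_{j,\fl}=\eta_j\eta_i^{-1}\gamma_{i,\fl}$ for all $\gamma\in W$. Let $B'\subset A_N^2$ be the projection of $B_N$ to the factors $i$ and $j$. The $\fl$-component of $V_\ell B'$ has rank one over $K_\fl$, so $\dim B'=d$. Hence $B'$ is, up to isogeny, the graph of an element of $\End(A_N)\ot\Q$ commuting with $K$. This element lies in $K$, and it equals $\eta_j\eta_i^{-1}$ in $K_\fl$. So $\eta_j\eta_i^{-1}\in T(F)$ and $i=j$.

\emph{Step 2: choice of translations.} Let $r$ be the length of $Z$, and let $I=\{1,\dots,m\}\times\{1,\dots,r\}$. By Lemma \ref{L:one} there are $Q_{j,a}\in K_\fl$, for $(j,a)\in I$, such that for each $j$ the $r$ sections $\rho(\eta_jQ_{j,a})s_j$ restrict to a basis over $Z$. If we replace every $Q_{j,a}$ by $Q_j+Q_{j,a}$, with $Q_j\in K_\fl$, they still restrict to a basis over a translate of $Z$.

Let $\mathfrak S$ be the set of maps $\alpha\colon I\to\{1,\dots,m\}$ all of whose fibres have $r$ elements, and let $\alpha_0(j,a)=j$. For $\alpha\in\mathfrak S$ put
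\[H_\alpha=\sum_{(j,a)\in I}h_{\alpha(j,a)}(Q_j+Q_{j,a})\in\mathrm{Hom}_{\Q_\ell}(W,\Q_\ell).\]
For $\alpha\neq\alpha_0$, the difference $H_\alpha-H_{\alpha_0}$ is a non-constant affine function of $(Q_j)_j$. Otherwise $\sum_ah_{\alpha(j,a)}=rh_j$ for all $j$. Choose a positive definite quadratic form $\|\cdot\|^2$ on the $\Q$-span of the $h_i$. By convexity $\sum_a\|h_{\alpha(j,a)}\|^2\geq r\|h_j\|^2$, with equality only if $h_{\alpha(j,a)}=h_j$ for all $a$. The two sides have the same sum over $j$. So equality holds for every $j$, and $\alpha=\alpha_0$ by Step 1.

We can therefore choose $(Q_j)_j$ so that, for every $\alpha\neq\alpha_0$, the form $H_\alpha-H_{\alpha_0}$ is not $\Z_\ell$-valued on the lattice $W_0=W\cap(N\Lambda\ot\Z_\ell)^m$. From now on we write $Q_{j,a}$ for $Q_j+Q_{j,a}$. Let $N'$ be $N$ times a power of $\ell$, so large that all $\rho(\eta_iQ_{j,a})s_i$ are sections of $\cL_{N'}$.

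\emph{Step 3: the determinant.} Let $\cE$ be the vector bundle of rank $r$ on $A_{N'}$ with fibre $H^0(x+Z,\cL_{N'})$ at $x$. It is pulled back from $A_N$. A section $s$ of $\cL_{N'}$ gives a section $\hat s$ of $\cE$. For $(j,a)\in I$, the tuple $\bigl(\widehat{\rho(\eta_iQ_{j,a})s_i}\bigr)_i$ is a section of the bundle $\bigoplus_i\mathrm{pr}_i^*\cE$ of rank $mr$ on $A_{N'}^m$. Let $\mathcal D$ be the exterior product of these $mr$ sections. Laplace expansion gives
\[\mathcal D=\sum_{\alpha\in\mathfrak S}\pm\mathcal D_\alpha,\qquad\mathcal D_\alpha=\bigotimes_{i=1}^m\mathrm{pr}_i^*\bigwedge_{\alpha(j,a)=i}\widehat{\rho(\eta_iQ_{j,a})s_i}.\]

An element $\gamma\in W_0$ defines a point of $B_{N'}$ in the kernel of $A_{N'}^m\to A_N^m$. So it acts on the restrictions of these sections to $B_{N'}$ as a deck transformation. It fixes the $s_i$. By \eqref{E:Heis} it multiplies $\mathcal D_\alpha$ by $\psi_{\Q_\ell}(\pm H_\alpha(\gamma))$, where $\psi_{\Q_\ell}$ has kernel $\Z_\ell$ and the sign is independent of $\alpha$. By Step 2, and since $p\neq\ell$, the character of $\mathcal D_{\alpha_0}$ differs from that of every other $\mathcal D_\alpha$.

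Each factor of $\mathcal D_{\alpha_0}$ is a non-zero section of $\det\cE$, again by Step 2. As $B_{N'}$ is irreducible and projects onto each factor, $\mathcal D_{\alpha_0}$ is non-zero on $B_{N'}$. It follows that $\mathcal D$ is non-zero on $B_{N'}$.

\emph{Step 4: proof of \textup{(i)}.} For a lattice $M_1\subset K_\fl$ consider the closed set
\[\{b\in B_{N'}:\ \mathcal D(b+b(Q))=0\text{ for all }Q\in M_1\}.\]
These sets decrease as $M_1$ grows. Their intersection is empty, because $b(K_\fl)$ is dense. So one of them is empty. Fix such an $M_1$, and let $M$ be a lattice containing $M_1$ and all the $Q_{j,a}$.

Given $P_0$, there is $P\in P_0+M_1$ with $\mathcal D(b(P))\neq0$. Since $\eta_i$ has norm one,
\[\rho(\eta_iP)\rho(\eta_iQ_{j,a})=\psi\bigl(\pair{P}{Q_{j,a}}/2\bigr)\,\rho(\eta_i(P+Q_{j,a})),\]
and the scalar does not depend on $i$. The operator $\rho(\eta_iP)$ identifies the fibre of $\cE$ at $[\eta_iP]$ with $H^0(Z,\cL)$. So $\mathcal D(b(P))\neq0$ means that the vectors $\mathbf s(P+Q_{j,a})$ form a basis of $H^0(Z,\cL)^m$.

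\emph{Step 5: proof of \textup{(ii)}.} The conclusion of Lemma \ref{L:one} holds for the $s_i$ over $\Qbar$, since it holds for their reductions at one suitable place. Steps 1--4 used nothing else about the ground field. So they produce $B_{N'}$, $\mathcal D$, $M_1$ and $M$ over $\Qbar$. The set $b(M_1)$ is finite, so these data are defined over a number field. The translates of $\mathcal D$ by $b(M_1)$ have no common zero on $B_{N'}$. Hence they have none on the fibres of its closure in the abelian scheme $A_{N'}^m$, outside finitely many primes. These fibres contain the reductions of all the points $b(P)$, and the last paragraph of Step 4 applies to them.
\end{proof}

\section{Proof of the main results}\label{S:proof}
\subsection{Eigenvectors at $\fl$}
Put $V_k=V\cap\Gamma^{\ell^k}$. For large $k$ it equals $\Gamma^{\ell^k}$.

\begin{lm}\label{L:eigen}
For each lattice $M\subset K_\fl$ there is a constant $c$ with the following property. If $\nu\in\fX^+$ has order $\ell^n$ and $k\geq n/2+c$, then there is $P_0\in K_\fl$ such that
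\[\omega_\chi(t)\rho(P)\vp_\fl^0=\nu(t)\rho(P)\vp_\fl^0\qquad\text{for all }t\in V_k\text{ and }P\in P_0+M.\]
\end{lm}
\begin{proof}
Let $|\cdot|$ be the supremum norm of $K_\fl$ with $|\ell|=\ell^{-1}$. The constant $C$ and the implied constants below do not depend on $\nu$, $n$ or $k$. We have $|t-1|\ll\ell^{-k}$ on $V_k$, and $V_k$ contains all $t\in T_\fl$ with $|t-1|\leq\ell^{-k}/C$. The map
\[g(t)=\delta(t-\bar t)/2=\delta\log t+O(|t-1|^3)\]
is an analytic isomorphism from a neighbourhood of $1$ in $T_\fl$ onto a neighbourhood of $0$ in $F_\fl$. The vector $\vp^0_\fl$ is fixed by $\rho(2\Lambda_\fl)$. So (W1) and \eqref{E:Heis} give, for $t\in V$ with $(t-1)P\in2\Lambda_\fl$,
\begin{equation}\label{E:eigen}
\omega_\chi(t)\rho(P)\vp_\fl^0=\rho(tP)\vp^0_\fl=\psi\bigl(\Nm P\cdot g(t)\bigr)\rho(P)\vp_\fl^0 .
\end{equation}
We first find $P_0$ with $|P_0|\ll\ell^{n/2}$ such that $\nu(t)=\psi(\Nm P_0\cdot g(t))$ on $V_k$, provided $c$ is large.

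Suppose that $\fl$ is split. On $V$ we can write $\nu(t)=\psi(\beta\delta\log t)$ with $\beta\in F_\fl$ and $|\beta|\ll\ell^n$. On $V_k$ this equals $\psi(\beta g(t))$, since $\ell^{n-3k}$ is small. As $K_\fl=F_\fl\times F_\fl$, we have $\beta=\Nm P_0$ with $|P_0|\ll\ell^{n/2}$.

Suppose that $\fl$ is non-split. By the choice of $\tau$, the character $\nu$ of $T_\fl$ occurs in $\omega_\chi$. The vectors $\rho(P)\vp_\fl^0$ span $\cS(F_\fl)$, so some $\rho(P_0)\vp^0_\fl$ has a non-zero $\nu$-component. Whenever \eqref{E:eigen} applies to $t$ and $P_0$, the eigenvalue must then be $\nu(t)$. Since $\nu$ is trivial on $V_n$, we get $\psi(\Nm P_0\cdot g(t))=1$ for $|t-1|\leq\min(\ell^{-n},|P_0|^{-1})/C$. Hence
\[|P_0|^2\min(\ell^{-n},|P_0|^{-1})\ll1,\]
that is, $|P_0|\ll\ell^{n/2}$. Now \eqref{E:eigen} applies to all $t\in V_k$, and $P_0$ is as required.

Finally, let $P\in P_0+M$ and $t\in V_k$. Both $(t-1)P$ and $(\Nm P-\Nm P_0)g(t)$ have norm $\ll\ell^{n/2-k}\leq\ell^{-c}$. For large $c$ the lemma follows from \eqref{E:eigen}.
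\end{proof}

\subsection{The lower bound}
Fix $p\neq\ell$. Let $\lambda$ and $Z$ be as in \S\ref{SS:loc}, and write $\lambda=b_p\lambda_0$ with $v_p(b_p)=v_p(\lambda)$. Then $\lambda_0$ is $R$-valued, and its reduction is a non-zero linear form on $H^0(Z_{/\kk},\cL)$. Put $\vp^\fl=\bigotimes_{v\neq\fl}\vp_v$, the product being over finite places. For $\vp\in\cS(F_\fl,R)$ define
\[\Psi_\vp(t)=\frac{\Theta\bigl(\omega_\chi(t)(\vp_\infty\ot\vp^\fl\ot\vp)\bigr)}{b_p\,\Omega_\vartheta\,\Omega_\Sigma^\kappa}.\]
This is a locally constant function on $\cG$. By weak approximation, each class in $\cG$ has a representative whose components above $p$ lie in the $U_v$, and so fix $\vp_p$. By \eqref{E:lambda} and Lemma \ref{L:integral}, $\Psi_\vp$ takes values in $R$. Give $\cG$ the Haar measure for which $V$ has volume one. As $V$ is pro-$\ell$,
\[I(\nu,\vp):=\int_\cG\nu^{-1}(t)\Psi_\vp(t)\,dt\in R.\]
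The period $\cP_{\chi\nu}(\vp_\infty\ot\vp^\fl\ot\vp)$ equals $b_p\Omega_\vartheta\Omega_\Sigma^\kappa[U_\fl:V]^{-1}I(\nu,\vp)$. Inserting this, \eqref{E:arch} and \eqref{E:Omega} in \eqref{E:Rallis}, we obtain
\begin{equation}\label{E:main}
\Lalg(\chi\nu)\cdot J_\fl(\chi\nu,\vp)\prod_{v\neq\fl}J_v(\chi\nu,\vp_v)=\pm\frac{C_\tau\,b_p^2}{[U_\fl:V]^2}\cdot I(\nu,\vp)^2 .
\end{equation}
Take the least valuation of each side as $\vp$ varies, and apply \eqref{E:away} and Lemma \ref{L:l}. For $\nu\in\fX^+$ of order larger than a bound independent of $p$, this gives
\begin{equation}\label{E:val}
v_p\bigl(\Lalg(\chi\nu)\bigr)=\mu_p(\chi)+2\min_\vp v_p\bigl(I(\nu,\vp)\bigr)\ \geq\ \mu_p(\chi).
\end{equation}

\subsection{Proof of Theorem \ref{T:C}}
Choose representatives $t_1,\dots,t_m\in T(\A_{F,f})$ of $\Delta$ whose components above $p$ lie in the $U_v$. Let $\eta_i$ be the component of $t_i$ at $\fl$.

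The $\eta_i$ are distinct modulo $T(F)$. Indeed, suppose that $\eta_i=\alpha\eta_j$ with $\alpha\in T(F)$. Then $t=t_it_j^{-1}\alpha^{-1}$ has trivial component at $\fl$, and some positive power of $t$ is $\alpha'u$ with $\alpha'\in T(F)$ and $u\in U^\fl$. Looking at $\fl$ we see that $\alpha'=1$. The groups $T_v/U_v$ are torsion free, so $t\in U^\fl$ and $i=j$.

Let $s_i$ be the section attached by Lemma \ref{L:integral} to the primitive vector
\[\omega_\chi(\eta_i)\vp_\fl^0\ot\bigotimes_{v\nmid p\fl}\omega_\chi(t_{i,v})\vp_v .\]
Its reduction is non-zero. Let $M$ be the lattice given by Theorem \ref{T:indep}(i) for these reductions and $Z_{/\kk}$.

For all but finitely many $p$ we use the same $\tau$, the same $\vp_v$ and the same $t_i$, and we have $\vp_p=\vp_p^0$. For these $p$ the $s_i$ are fixed sections over $\Qbar$, and $Z$ is an infinitesimal neighbourhood of the origin of fixed order. By Theorem \ref{T:indep}(ii), one lattice $M$ serves for all but finitely many $p$, whatever $\iota_p$ is. So only finitely many sets of data $(\tau,V,M)$ occur, and one integer $c$ satisfies Lemma \ref{L:eigen} for all $p$. We enlarge $c$ so that $V_k=\Gamma^{\ell^k}$ for $k\geq c$, and so that \eqref{E:val} holds for orders larger than $\ell^{2c+1}$.

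Let $\nu\in\fX^+$ have order $\ell^n$ with $n>2c+1$. Put $k=\lceil n/2\rceil+c$, so that $k<n$, and take $P_0$ from Lemma \ref{L:eigen}. The reduction of $\lambda_0$ is non-zero. By Theorem \ref{T:indep} there is therefore $P\in P_0+M$ such that
\[S=\sum_{i=1}^m\lambda_0\bigl((\rho(\eta_iP)s_i)|_Z\bigr)\]
is a unit. Put $\vp=\rho(P)\vp_\fl^0$. By (W1) and \eqref{E:lambda} we have $S=\sum_{t\in\Delta}\Psi_\vp(t)$. By Lemma \ref{L:eigen}, the function $\nu^{-1}\Psi_\vp$ is invariant under $V_k$. Orthogonality of characters gives
\[\ell^{-kf}\sum_{\nu'^{\ell^k}=1}I(\nu\nu',\vp)=\int_{\Delta V_k}\nu^{-1}(t)\Psi_\vp(t)\,dt=\frac{S}{[V:V_k]}.\]
The right side is a unit, so some $I(\nu\nu',\vp)$ is a unit. By \eqref{E:main}, $\Lalg(\chi\nu\nu')\neq0$, so $\nu\nu'\in\fX^+$. Its order is $\ell^n$, since $k<n$. Both assertions of the theorem now follow from \eqref{E:val}. \qed

\subsection{Proof of Theorem \ref{T:A}}
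We use the reciprocity law for critical Hecke $L$-values of CM fields \cite{Bla}, in the following weak form. There is a number field $E_0$ such that, for all $g\in\Gal(\Qbar/E_0)$ and all $\nu\in\fX$,
\begin{equation}\label{E:rec}
g\bigl(\Lalg(\chi\nu)\bigr)=(\text{a root of unity})\cdot\Lalg(\chi\cdot(g\circ\nu)).
\end{equation}
The decomposition group of $v_p$ in $\Gal(\Qbar/E_0)$ acts on the $\ell$-power roots of unity through the closed subgroup of $\Z_\ell^\times$ generated by $p^j$, for some $j\leq[E_0:\Q]$. This subgroup contains $1+\ell^r\Z_\ell$, where $r=n_p+c'$ and $c'\geq0$ depends only on $E_0$. By \eqref{E:rec}, $v_p(\Lalg(\chi\nu^a))=v_p(\Lalg(\chi\nu))$ whenever $a\equiv1\pmod{\ell^r}$.

Now let $\Gamma\simeq\Z_\ell$, and let $\nu\in\fX^+$ have order $\ell^n$ with $n\geq2r+2c+2$, where $c$ is the constant of Theorem \ref{T:C}. The character $\nu'$ provided by that theorem has order dividing $\ell^{n-r}$. Hence $\nu\nu'=\nu^a$ with $a\equiv1\pmod{\ell^r}$, and $v_p(\Lalg(\chi\nu))=\mu_p(\chi)$. The last assertion of the theorem is Proposition \ref{P:loc}. \qed

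\subsection{Proof of Corollary \ref{C:B}}
The proofs above show that, for $p$ outside a finite set, the constant $c$ of Theorem \ref{T:A} does not depend on $\iota_p$. After enlarging this set, $\mu_p(\chi)=0$ for all such $p$ and all $\iota_p$.

Fix $j\geq1$. There are finitely many $\nu$ of order less than $\ell^{2j+c}$, and their non-zero $L$-values are units outside a finite set of primes. By Theorem \ref{T:A}, all but finitely many primes with $n_p\leq j$ therefore have the required property. The primes with $n_p>j$ lie in a bounded number of residue classes modulo $\ell^{j+1}$, so they have density $O(\ell^{-j})$. Letting $j$ tend to infinity finishes the proof. \qed

\end{document}
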